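# Learning Depth-3 $GF(2)$ Circuits in Subexponential Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that depth-3 arithmetic circuits over $GF(2)$, that is, sums of $s$ products of affine forms, can be PAC learned under every distribution in time $n^{O(\sqrt{n\log s})}$. No fan-in is restricted and no membership queries are used. The same bound holds for $s$-term DNFs of parities, that is, unions of $s$ affine subspaces. To our knowledge, no $2^{o(n)}$-time distribution-free algorithm was known for either class at polynomial size. For DNFs of parities the exponent is optimal up to a factor of $O(\log n)$, assuming that the known attacks on low-noise LPN are essentially the best possible.

The algorithm rests on a composition theorem for a hereditary version of certifying degree. This theorem also gives subexponential-time learners for depth-4 circuits of bounded bottom fan-in, and for $AC^0[\oplus]$ circuits with slightly more than linearly many AND and OR gates.

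## 1 Introduction

**Background and motivation.** Diakonikolas, Lee, Matulef, Servedio and Wan [DLM⁺08] obtained a time-efficient tester for sparse $GF(2)$ polynomials by implicitly running a learning algorithm of Schapire and Sellie [SS96]. They asked which other classes can be handled in this way. Their method needs an efficient learner for the class, and such learners are scarce. This paper concerns that underlying problem: how far beyond sparse polynomials does nontrivial learning extend?

A sparse polynomial is an arithmetic circuit of depth 2. The next class consists of the *depth-3 circuits*
$$f(x)=\sum_{j=1}^{s}\ \prod_i \ell_{j,i}(x),\qquad x\in\{0,1\}^n,$$
where the $\ell_{j,i}$ are affine forms over $GF(2)$. We call $s$ the *size*. This class contains every function that becomes $s$-sparse after an affine change of variables. Replacing the outer sum by an OR gives the *DNFs of parities* [CS16]. Classes of this kind have also been studied as sources of simple weak pseudorandom functions [ABG⁺14, BCG⁺21].

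Sparse polynomials can be learned from random examples, under any distribution, in time $n^{O(\sqrt{n\log s})}$ [HS07]. The known algorithms for depth-3 circuits use queries, and each needs a further restriction. Some take time exponential in the fan-in of the products [BBB⁺00, KS06]. Others need a bounded number of products [Shp09, KaS09]. The quasipolynomial-time learner for $AC^0[\oplus]$ [CIKK16] works under the uniform distribution.

**Our result: learning depth-3 circuits under any distribution.** We show that the bound of [HS07] for depth 2 holds at depth 3.

**Theorem 1.** *Let $s\ge 2$. Depth-3 $GF(2)$ circuits of size $s$ and $s$-term DNFs of parities over $\{0,1\}^n$ can be learned by a deterministic online algorithm whose mistake bound and time per trial are $n^{O(\sqrt{n\log s})}$. Both quantities are $2^{o(n)}$ whenever $s=2^{o(n)}$. Hence both classes are PAC learnable under every distribution, from random examples alone, in time $n^{O(\sqrt{n\log s})}\cdot\mathrm{poly}(1/\epsilon,\log(1/\delta))$.*

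In particular, at polynomial size every candidate weak pseudorandom function in either class can be broken in time $2^{\tilde O(\sqrt n)}$.

For DNFs of parities the dependence on both $n$ and $s$ is nearly optimal. Let $\mathrm{LPN}(m,\mu)$ be the decision version of learning parity with noise, in dimension $m$ with noise rate $\mu$. At inverse-polynomial noise rates the best known attacks take time $2^{\Theta(\mu m)}$, up to polynomial factors (see [EKM17]).

**Theorem 2.** *Assume that for $m^{-1/2}\le\mu\le m^{-1/4}$, solving $\mathrm{LPN}(m,\mu)$ with advantage $1/(4m)$ takes time $2^{\Omega(\mu m)}$. Then for $n\le s\le 2^{\sqrt n}$, PAC learning $s$-term DNFs of parities from random examples takes time $2^{\Omega(\sqrt{n\log s})}$.*

Section 4.2 extends Theorem 1 to deeper circuits and to other moduli.

**Techniques.** The classical subexponential learners for DNFs and sparse polynomials [Bsh96, HS07] use a simple observation. If many terms are wide, then some variable occurs in a large fraction of them, and fixing it simplifies the function. With parities at the bottom this fails, because wide products need not share any linear form. Methods based on polynomial threshold functions also fail, because our classes contain all parities.

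We use *certifying polynomials* in place of variable restrictions. Following Kopparty and Srinivasan [KS18], a certifying polynomial for $f$ is a nonzero polynomial on whose support $f$ is constant. On the full cube such a polynomial is easy to find for our classes. A wide product is supported on a subspace of large codimension, and counting dimensions gives one low-degree polynomial that vanishes on all of these subspaces. Braun [Bra26] used a count of this kind in proof complexity. Pang [Pan26] combined dimension counting with the approximators of Razborov and Smolensky [Raz87, Smo87], obtaining a multiplier that annihilates their errors. This gave a degree–size relation for resolution over polynomials.

**Current approach.** Distribution-free learning needs a certifying polynomial relative to *every* set $D\subseteq\{0,1\}^n$. The set $D$ may lie inside the union of the wide products, so we cannot ask that they all vanish. We instead shorten each product, and measure the resulting error set by its Hilbert function relative to that of $D$. If this is small, one low-degree polynomial vanishes on all the errors but not on all of $D$.

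This is Theorem 3. It is a counterpart, for sets of points, of the multiplier argument of [Bra26, Pan26]. We prove it from scratch but claim no novelty for that mechanism.

From it we derive a composition theorem for *hereditary* certifying degree (Theorem 4). Its form follows the shared-input composition theorem of Bun, Kothari and Thaler [BKT21] for real approximate degree, where the inner functions are ANDs of literals. We then show that a function of low hereditary certifying degree is a nested difference of subspaces in the space of low-degree monomials. The closure algorithm of Helmbold, Sloan and Warmuth [HSW90, HSW92] therefore learns it, without ever finding the affine forms.

**Organization.** Section 2 gives definitions and Section 3 states the structural results. Section 4 presents the algorithm and its applications. Appendix A proves the structural results, Appendix B analyzes the algorithm, and Appendix C proves Theorem 2.

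## 2 Preliminaries and Background

*Notation:* Logarithms are base 2. We fix a finite field $\mathbb F=GF(q)$ and view $\{0,1\}^n$ as a subset of $\mathbb F^n$. Theorem 1 uses only $q=2$. We write $P_w$ for the space of polynomials of total degree at most $w$.

**Conjunctions:** The following definition covers all the product gates that we consider.

**Definition 1.** *A function $T:\{0,1\}^n\to\{0,1\}$ is a* degree-$k$ conjunction *if there is a linear space $V\subseteq P_k$ such that $T(x)=1$ exactly when every $\ell\in V$ vanishes at $x$.*

An AND of any number of $\{0,1\}$-valued polynomials $u_i\in P_k$ is a degree-$k$ conjunction, with $V$ spanned by the $1-u_i$. In particular, a product of affine forms over $GF(2)$ is a degree-1 conjunction.

**Restrictions and certifying degree:** For $D\subseteq\{0,1\}^n$ and a polynomial $g$, let $D[g]=\{x\in D: g(x)\neq0\}$.

**Definition 2.** *The* hereditary certifying degree $\mathrm{hc}(f)$ *of $f:\{0,1\}^n\to\{0,1\}$ is the least $\Delta$ with the following property. For every nonempty $D\subseteq\{0,1\}^n$ there is a $g\in P_\Delta$ such that $D[g]$ is nonempty and $f$ is constant on $D[g]$.*

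**Lemma 1.** *If $f$ is computed by a polynomial of degree $d$, then $\mathrm{hc}(f)\le d$. In particular $\mathrm{hc}(f)\le n$ always. If $f$ is a decision list of literals, such as an OR, then $\mathrm{hc}(f)\le1$.*

*Proof.* In the first case take $g=1$ if $f$ vanishes on $D$, and $g=f$ otherwise. For a decision list, let $g$ be the first literal in the list that is satisfied somewhere on $D$. If there is none, let $g=1$. ∎

**Hilbert functions:** For $A\subseteq\{0,1\}^n$, let $H_A(w)$ be the dimension of the space of restrictions to $A$ of polynomials in $P_w$. Equivalently, it is the rank of the family of evaluation maps $g\mapsto g(x)$ on $P_w$, for $x\in A$. Three properties are immediate.

- If $A\subseteq B$ then $H_A(w)\le H_B(w)$.
- $H_{A\cup B}(w)\le H_A(w)+H_B(w)$.
- If $E\subseteq D$ and $H_E(w)<H_D(w)$, then some $g\in P_w$ vanishes on $E$ but not on all of $D$.

### 2.1 Background on online learning

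In each trial an online learner receives an arbitrary point $x$, predicts $f(x)$, and is then told the correct value. We use the following standard conversion [Ang88, Lit88]. Suppose a deterministic online learner makes at most $B$ mistakes on any sequence, and takes time at most $B\ge n$ per trial. Then there is a PAC learner for every distribution, with error $\epsilon$ and confidence $1-\delta$, that runs in time $\mathrm{poly}(B,1/\epsilon,\log(1/\delta))$.

## 3 On restrictions which simplify wide conjunctions

The first theorem says that every set $D$ has a nonempty part, cut out by a low-degree polynomial, on which all the given conjunctions are short. The degree of the polynomial can be traded against their length.

**Theorem 3.** *Let $k,w\ge1$ be integers, and let $T_1,\dots,T_s$ be degree-$k$ conjunctions, defined by spaces $V_1,\dots,V_s$. Put*
$$\lambda=(1+n/w)^k,\qquad r=\lceil 2\lambda\ln(2s)\rceil .$$
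*For every nonempty $D\subseteq\{0,1\}^n$ there are a polynomial $g\in P_{w+k}$ and elements $\ell_{j,1},\dots,\ell_{j,r}\in V_j$ such that:*

1. *$D[g]$ is nonempty.*
2. *For every $j$ and every $x\in D[g]$, we have $T_j(x)=\prod_{i=1}^r\bigl(1-\ell_{j,i}(x)^{q-1}\bigr)$.*

For $k=1$ and $w\approx\sqrt{n\log s}$, both $\deg g$ and $r$ are $O(\sqrt{n\log s})$. A depth-3 $GF(2)$ circuit then agrees on $D[g]$ with a polynomial of that degree. More generally, any function of small hereditary certifying degree may be placed on top.

**Theorem 4.** *Let $f=F(T_1,\dots,T_s)$, where the $T_j$ are degree-$k$ conjunctions on $\{0,1\}^n$ and $F:\{0,1\}^s\to\{0,1\}$ satisfies $\mathrm{hc}(F)\le K$ for some $K\ge1$. Then*
$$\mathrm{hc}(f)\le 7(q-1)\,\bigl(n^k\,K\log(2s)\bigr)^{1/(k+1)} .$$

By Lemma 1, over $GF(2)$ we may take $K=1$ when $F$ is an XOR, an OR or a decision list.

**Corollary 1.** *If $f$ is a depth-3 $GF(2)$ circuit of size $s$, an $s$-term DNF of parities, or a decision list of $s$ ANDs of parities, then $\mathrm{hc}(f)\le7\sqrt{n\log(2s)}$.*

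*Remark.* Suppose $f$ is $0$ on all inputs of weight at most $n/4$, and $1$ on all inputs of weight at least $3n/4$. A nonzero multilinear polynomial of degree at most $t$ cannot vanish on a Hamming ball of radius $t$. Taking $D=\{0,1\}^n$ therefore gives $\mathrm{hc}(f)>n/4$. Some such $f$ has polynomial-size AND/OR circuits of depth 3 [Ajt83]. By Corollary 1, this function needs depth-3 $GF(2)$ circuits of size $2^{\Omega(n)}$. It also shows that no sublinear bound on $\mathrm{hc}$ holds for all of $AC^0$.

## 4 The learning algorithm Learn-Nested-Spans

Fix an integer $\Delta\le n$. Let $v(x)\in\mathbb F^N$ list the values at $x$ of the $N=\sum_{i\le\Delta}\binom ni$ multilinear monomials of degree at most $\Delta$. On the cube, the polynomials in $P_\Delta$ are exactly the linear functions of $v(x)$. The constant monomial ensures that $v(x)\ne0$.

---

Algorithm **Learn-Nested-Spans**$(n,\Delta)$

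Initialize subspaces $L_1=\dots=L_{2N+1}=\{0\}$ of $\mathbb F^N$. In each trial, on receiving $x$:

1. Find the least $i$ with $v(x)\notin L_i$.
2. Predict $0$ if $i$ is odd, and $1$ if $i$ is even.
3. If the prediction is wrong, replace $L_i$ by the span of $L_i$ and $v(x)$.

---

**Fig. 1.** The algorithm **Learn-Nested-Spans**.

Thus $L_1$ is spanned by positive examples, $L_2$ by negative examples that fall inside $L_1$, and so on. Hereditary certifying degree guarantees that this alternation stops.

**Theorem 5.** *If $\mathrm{hc}(f)\le\Delta$, then the index in Step 1 always exists, and **Learn-Nested-Spans** makes at most $2N^2$ mistakes on any sequence of examples labeled by $f$.*

### 4.1 Time and mistake complexity

Each trial takes time $\mathrm{poly}(n,N)$ by Gaussian elimination. For Theorem 1, take $\Delta=\min\{n,\lfloor7\sqrt{n\log(2s)}\rfloor\}$, which suffices by Corollary 1 and Lemma 1. Then $N\le(en/\Delta)^\Delta$. This is $n^{O(\sqrt{n\log s})}$, and it is $2^{o(n)}$ when $\log s=o(n)$. Theorem 1 now follows from Theorem 5 and Section 2.1.

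### 4.2 Deeper circuits and other moduli

The same algorithm applies whenever Theorem 4 gives a sublinear bound. Below, a $\mathrm{MOD}_p$ gate may be any Boolean function of a linear form modulo $p$.

**Corollary 2.** *For fixed $k$ and a fixed prime $p$, the following polynomial-size circuits are learnable online, and hence under every distribution.*

1. *Depth-4 arithmetic circuits ($\Sigma\Pi\Sigma\Pi$) over $GF(2)$ with bottom fan-in $k$, in time $2^{\tilde O(n^{k/(k+1)})}$.*
2. *$\mathrm{MOD}_p\circ\mathrm{AND}\circ\mathrm{MOD}_p$ and $\mathrm{OR}\circ\mathrm{AND}\circ\mathrm{MOD}_p$ circuits, in time $2^{\tilde O(n^{1-1/p})}$.*

*Proof.* For the first part apply Theorem 4 with $q=2$ and $K=1$. For the second, a $\mathrm{MOD}_p$ gate has degree at most $p-1$ over $GF(p)$, so take $q=p$ and $k=K=p-1$. In both cases conclude by Theorem 5. ∎

Theorem 4 can also be iterated.

**Corollary 3.** *Let $f$ be computed by a circuit of NOT gates and unbounded fan-in AND, OR and XOR gates. Let $S$ be $n$ plus the number of AND and OR gates. Suppose every path contains at most $h\ge1$ AND and OR gates. Then, over $GF(2)$,*
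$$\mathrm{hc}(f)\le 7\sqrt{n\log(2S)}\;\bigl(49\,S\log(2S)\bigr)^{1/2-2^{-h}} .$$
*For fixed $h$, such circuits are learnable in time $2^{\tilde O(n^{1-2^{-h}})}$ when $S=O(n)$, and in time $2^{\tilde O(n^{1-2\cdot4^{-h}})}$ when $S\le n^{1+2^{1-h}}$.*

*Proof.* Replace each OR by an AND with negations. Let $T_1,\dots,T_s$ be the $n$ variables together with the AND gates that have no AND gate below them. These are degree-1 conjunctions, and $s\le S$. We have $f=F(T_1,\dots,T_s)$, where the circuit $F$ has parameters $S$ and $h-1$.

Put $A=49S\log(2S)$. We claim that every circuit with parameters $S$ and $h$ has $\mathrm{hc}\le A^{1-2^{-h}}$. For $h=0$ the function is affine. For $h\ge1$, the circuit has at most $S$ inputs, so Theorem 4 and induction give
$$\mathrm{hc}\le\sqrt{A\cdot A^{1-2^{1-h}}}=A^{1-2^{-h}}.$$
Now apply Theorem 4 to $f$ with its actual number of inputs $n$ and with $K=A^{1-2^{1-h}}$. This gives the displayed bound, and the running times follow from Theorem 5. ∎

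Without XOR gates, subexponential learning of linear-size constant-depth circuits is due to [BKT21], whose algorithm is moreover agnostic. Corollary 3 allows any number of XOR gates in any position, but it needs noiseless labels.

### 4.3 Sketch of the lower bound

Take $m$ secret vectors $z_i$. A positive example is a random vector $a$ together with the $m$ noisy parities $\langle a,z_i\rangle+e_i$. A negative example is a uniformly random string. Under LPN the two kinds are indistinguishable.

Suppose the noise rate is a small multiple of $\sqrt{(\log s)/n}$. Then there are $s$ large sets of coordinates, at least one of which is free of noise except with probability $2^{-\Omega(\sqrt{n\log s})}$. Checking this condition is an $s$-term DNF of parities, so a fast learner would distinguish the two kinds of examples.

## 5 Conclusion and future directions

We have not determined whether membership queries help at depth 3. They give polynomial time for sparse polynomials [SS96], and a quasipolynomial-time exact learner for depth-3 $GF(2)$ circuits remains possible. Theorem 2 does not rule one out, since it concerns an OR at the top. A matching lower bound from LPN for an XOR at the top, without queries, is also open.

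Our learner is improper, so it does not by itself give a tester of the kind built in [DLM⁺08]. It would be interesting to know whether hypotheses of size close to $s$ can be found in subexponential time.

## A Proof of Theorems 3 and 4

Section A.1 bounds the growth of Hilbert functions. Section A.2 shows that one well-chosen equation of a conjunction shrinks the Hilbert function of its error set. Sections A.3 and A.4 finish the two proofs.

### A.1 The growth of Hilbert functions

The following inequality is classical. We include a proof for completeness.

**Lemma 2.** *For every $A\subseteq\{0,1\}^n$ and $t\ge1$, we have $H_A(t)\le(1+n/t)\,H_A(t-1)$. Consequently $H_A(w+k)\le\lambda H_A(w)$, where $\lambda=(1+n/w)^k$.*

*Proof.* Order all monomials by degree, breaking ties lexicographically. Call a monomial *standard* if its restriction to $A$ is not a linear combination of the restrictions of smaller monomials. Exactly $H_A(t)$ standard monomials have degree at most $t$. The order is preserved under multiplication by a monomial, so every multiple of a nonstandard monomial is nonstandard.

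Let $\mathcal S_t$ be the set of vectors $(e_0,\dots,e_n)$ of nonnegative integers with sum $t$ such that $x_1^{e_1}\cdots x_n^{e_n}$ is standard. Then $|\mathcal S_t|=H_A(t)$. Decreasing any positive entry of a vector in $\mathcal S_t$ by one gives a vector in $\mathcal S_{t-1}$. Hence
$$t\,|\mathcal S_t|=\sum_{e\in\mathcal S_t}\sum_{i=0}^ne_i\ \le\sum_{e'\in\mathcal S_{t-1}}\sum_{i=0}^n(e'_i+1)=(t+n)\,|\mathcal S_{t-1}| .$$
For the second statement, apply the first with $t=w+1,\dots,w+k$. ∎

### A.2 Cutting with one equation

**Lemma 3.** *Let $V\subseteq P_k$ be a linear space with no common zero in $A\subseteq\{0,1\}^n$. Then there is an $\ell\in V$ such that the set $A_0=\{x\in A:\ell(x)=0\}$ satisfies*
$$H_{A_0}(w+k)\le\Bigl(1-\frac1{2\lambda}\Bigr)H_A(w+k).$$

*Proof.* Choose a set $B\subseteq A$ of $H_A(w)$ points whose evaluation maps on $P_w$ are linearly independent. For each $x\in B$, the map $\ell\mapsto\ell(x)$ is a nonzero linear function on $V$. So a uniformly random $\ell\in V$ is nonzero at $x$ with probability $1-1/q\ge1/2$. Fix an $\ell$ that is nonzero on at least half of $B$. By Lemma 2,
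$$H_{A[\ell]}(w)\ \ge\ \frac{H_A(w)}2\ \ge\ \frac{H_A(w+k)}{2\lambda}.$$

Now consider the restriction map from $P_{w+k}|_A$ onto $P_{w+k}|_{A_0}$. Its kernel contains the functions $\ell p|_A$ for all $p\in P_w$. Such a function is zero exactly when $p$ vanishes on $A[\ell]$. These functions therefore form a space of dimension $H_{A[\ell]}(w)$, and
$$H_{A_0}(w+k)\le H_A(w+k)-H_{A[\ell]}(w).$$
Combining the two inequalities proves the lemma. ∎

### A.3 Proof of Theorem 3

Fix $j$ and start with $A=\{x\in D:T_j(x)=0\}$. The space $V_j$ has no common zero in $A$, and hence none in any subset of $A$. Apply Lemma 3 a total of $r$ times, each time to the zero set produced by the previous step. This gives $\ell_{j,1},\dots,\ell_{j,r}\in V_j$ such that
$$E_j=\{x\in D:\ T_j(x)=0,\ \ \ell_{j,1}(x)=\dots=\ell_{j,r}(x)=0\}$$
satisfies
$$H_{E_j}(w+k)\le e^{-r/(2\lambda)}H_D(w+k)\le\frac{H_D(w+k)}{2s}.$$

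The polynomial $p_j=\prod_i(1-\ell_{j,i}^{\,q-1})$ is the indicator of the common zeros of the $\ell_{j,i}$. It equals $1$ wherever $T_j=1$. So it agrees with $T_j$ on $D\setminus E_j$.

Let $E=\bigcup_jE_j$. Since $D$ is nonempty we have $H_D(w+k)\ge1$, and so
$$H_E(w+k)\le \tfrac12H_D(w+k)<H_D(w+k).$$
Hence some $g\in P_{w+k}$ vanishes on $E$ but not on all of $D$. The set $D[g]$ is nonempty and disjoint from every $E_j$, which gives both statements. ∎

### A.4 Proof of Theorem 4

Put
$$\Lambda=K\log(2s),\qquad M=(n^k\Lambda)^{1/(k+1)},\qquad w=\lceil4M\rceil .$$
Note that $\Lambda\ge1$ and $M\ge1$. If $w>n$, then $\mathrm{hc}(f)\le n<4M$ and we are done. So assume $w\le n$.

Given a nonempty $D$, take $g$ and $p_1,\dots,p_s$ from Section A.3. Each $p_j$ has degree at most $(q-1)kr$. Let
$$D'=\{(T_1(x),\dots,T_s(x)):x\in D[g]\}\subseteq\{0,1\}^s .$$
This set is nonempty. So there is a polynomial $G$ of degree at most $K$ such that $D'[G]$ is nonempty and $F$ is constant on it. Define
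$$g^*=g\cdot G(p_1,\dots,p_s).$$
Since $p_j=T_j$ on $D[g]$, the set $D[g^*]$ consists exactly of the points of $D[g]$ whose image lies in $D'[G]$. It is therefore nonempty, and $f$ is constant on it. We conclude that
$$\mathrm{hc}(f)\le w+k+(q-1)Kkr.\tag{1}$$

It remains to bound the right side. From $4M\le w\le n$ and $M^{k+1}=n^k\Lambda$ we get
$$\lambda\le(2n/w)^k\le\bigl(n/(2M)\bigr)^k=2^{-k}M/\Lambda .$$
Since $k2^{-k}\le1/2$, this gives $k\lambda\Lambda\le M/2$, and in particular $k\le M/2$. Also $r\le3\lambda\log(2s)$, so $Kkr\le3k\lambda\Lambda\le3M/2$. Finally $w\le5M$. Substituting into (1) gives $\mathrm{hc}(f)\le7(q-1)M$. ∎

## B Correctness of the algorithm

In this section we prove Theorem 5. Fix $f$ with $\mathrm{hc}(f)\le\Delta$. Let $Z_0=\{0,1\}^n$, and for $i\ge1$ define
$$W_i=\mathrm{span}\{v(x):x\in Z_{i-1},\ f(x)\equiv i \!\!\pmod 2\},\qquad Z_i=\{x\in Z_{i-1}:v(x)\in W_i\}.$$
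These objects depend on $f$ but not on the sequence of examples.

**Lemma 4.** *$Z_{2N}$ is empty.*

*Proof.* We have $H_{Z_0}(\Delta)=N$, and $H_Z(\Delta)=0$ only when $Z$ is empty. So it suffices to show that $H_{Z_{i+2}}(\Delta)<H_{Z_i}(\Delta)$ whenever $Z_i$ is nonempty.

Apply Definition 2 with $D=Z_i$. We obtain $g\in P_\Delta$ and a bit $b$ such that $Z_i[g]$ is nonempty and $f=b$ on it. Thus $g$ vanishes at every point of $Z_i$ with label $1-b$.

Choose $j\in\{i+1,i+2\}$ with $j\equiv1-b\pmod2$. Since $Z_{j-1}\subseteq Z_i$, the linear function on $\mathbb F^N$ that represents $g$ vanishes on $W_j$. Hence $g$ vanishes on $Z_j$, which contains $Z_{i+2}$. As $g$ does not vanish on all of $Z_i$, the inequality is strict. ∎

*Proof of Theorem 5.* We show that $L_i\subseteq W_i$ for all $i$ at all times. This holds initially. Assume it holds before a trial with input $x$. By Lemma 4 we have $W_{2N+1}=\{0\}$, so the index $i$ of Step 1 exists.

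For each $j<i$ we have $v(x)\in L_j\subseteq W_j$. By induction on $j$, it follows that $x\in Z_{i-1}$. If the prediction is wrong, then $f(x)\equiv i\pmod2$, and so $v(x)\in W_i$. The update therefore preserves the invariant, and it occurs at an index $i\le2N$.

Each mistake increases $\sum_{i\le2N}\dim L_i$ by one, and this sum is at most $2N^2$. ∎

## C Proof of Theorem 2

In $\mathrm{LPN}(m,\mu)$ we must distinguish two oracles. The first has a uniformly random secret $z\in GF(2)^m$. It returns independent samples $(a,\langle a,z\rangle+e)$, where $a$ is uniform and the bit $e$ is $1$ with probability $\mu$. The second returns uniformly random pairs. The reduction follows the usual pattern of turning decryption into a learning problem [KV94].

**Parameters.** Let $n$ be large, and put
$$b=2\Bigl\lfloor\frac{\log s}4\Bigr\rfloor,\qquad u=\Bigl\lfloor\sqrt{n/(2b)}\Bigr\rfloor,\qquad m=bu^2,\qquad\mu=\frac1{64u}.$$
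Then $m=\Theta(n)$, $2m\le n$, and $\mu m=bu/64=\Theta(\sqrt{n\log s})$. We also have $\mu=\sqrt{b/m}/64$. Since $b\to\infty$ and $b\le\sqrt n/2$, this lies in $[m^{-1/2},m^{-1/4}]$ for large $n$.

**The target.** Split $[m]$ into $u$ blocks, and split each block into $b$ groups of $u$ indices. Let $\mathcal I$ be the family of all sets that are a union of $b/2$ groups from a single block. Each set in $\mathcal I$ has $bu/2$ elements, and $|\mathcal I|\le u2^b\le\sqrt n\sqrt s\le s$. For $z_1,\dots,z_m\in GF(2)^m$, define
$$f_z(a,y)=\bigvee_{I\in\mathcal I}\ \bigwedge_{i\in I}\ \bigl[\,y_i=\langle a,z_i\rangle\,\bigr],\qquad a,y\in GF(2)^m .$$
This is a DNF of parities with at most $s$ terms. We pad its input with zeros to length $n$.

Let $\mathcal R_z$ be the distribution of $(a,y)$ in which $a$ is uniform and $y_i=\langle a,z_i\rangle+e_i$, with independent noise bits of rate $\mu$. Let $\mathcal U$ be the uniform distribution on pairs $(a,y)$. Put $\eta=2^{-bu/4}$.

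**Lemma 5.** *For every $z$, we have $\Pr_{\mathcal R_z}[f_z=0]\le\eta$ and $\Pr_{\mathcal U}[f_z=1]\le\eta$.*

*Proof.* Under $\mathcal R_z$, each group contains a noisy index with probability at most $u\mu=1/64$, independently of the other groups. If $f_z=0$, then every block has at least $b/2$ such groups. This has probability at most $(2^b\,64^{-b/2})^u=2^{-2bu}$.

Under $\mathcal U$, each term is satisfied with probability $2^{-bu/2}$. A union bound gives $u2^b2^{-bu/2}$, which is at most $\eta$ once $u\ge16$ and $b\ge2$. ∎

**The reduction.** Suppose a learner with $\epsilon=\delta=1/10$ runs in time $t$, including the time to evaluate its hypothesis. If $(t+1)\eta>1/20$, then $t=2^{\Omega(bu)}$ and we are done. So assume $(t+1)\eta\le1/20$.

We are given an oracle that samples either from $\mathcal R_z$, for a random $z$, or from $\mathcal U$. To generate a labeled example, choose a random bit $c$. Draw $x$ from the oracle if $c=1$, and from $\mathcal U$ if $c=0$, and output $(x,c)$. Run the learner on such examples. Accept if it finishes within its time bound and its hypothesis predicts the label of one fresh example.

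If the oracle is $\mathcal U$, the fresh label is independent of everything else, so we accept with probability at most $1/2$.

Suppose the oracle is $\mathcal R_z$. We use at most $t+1$ examples. By Lemma 5, all their labels agree with $f_z$ except with probability $1/20$. With labels given by $f_z$, the prediction is correct with probability at least $0.9^2$. So we accept with probability at least $0.81-0.05>3/4$. This distinguishes the two oracles with advantage at least $1/4$.

Finally, consider the $m+1$ hybrid oracles in which the first $i$ coordinates of $y$ are uniform and the remaining ones are noisy parities. Given an $\mathrm{LPN}(m,\mu)$ oracle, choose a random $i\in[m]$ and use its samples for $(a,y_i)$. Fill the earlier coordinates with random bits, and the later ones with noisy parities of secrets that we choose at random. This simulates hybrid $i-1$ or hybrid $i$, according to the type of the oracle.

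We have thus solved $\mathrm{LPN}(m,\mu)$ with advantage $1/(4m)$ in time $t\cdot\mathrm{poly}(n)$. By assumption, $t=2^{\Omega(\mu m)}=2^{\Omega(\sqrt{n\log s})}$. ∎

## References

[ABG⁺14] A. Akavia, A. Bogdanov, S. Guo, A. Kamath, A. Rosen. Candidate weak pseudorandom functions in $AC^0\circ MOD_2$. ITCS 2014.

[Ajt83] M. Ajtai. $\Sigma^1_1$-formulae on finite structures. *Ann. Pure Appl. Logic* 24, 1983.

[Ang88] D. Angluin. Queries and concept learning. *Machine Learning* 2, 1988.

[BBB⁺00] A. Beimel, F. Bergadano, N. Bshouty, E. Kushilevitz, S. Varricchio. Learning functions represented as multiplicity automata. *J. ACM* 47, 2000.

[BCG⁺21] E. Boyle, G. Couteau, N. Gilboa, Y. Ishai, L. Kohl, P. Scholl. Low-complexity weak pseudorandom functions in $AC^0[MOD2]$. CRYPTO 2021.

[BKT21] M. Bun, R. Kothari, J. Thaler. Quantum algorithms and approximating polynomials for composed functions with shared inputs. *Quantum* 5, 2021.

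[Bra26] K. Braun. An exponential lower bound for the bit pigeonhole principle in resolution over parities. arXiv:2609.23015.

[Bsh96] N. Bshouty. A subexponential exact learning algorithm for DNF using equivalence queries. *Inform. Process. Lett.* 59, 1996.

[CIKK16] M. Carmosino, R. Impagliazzo, V. Kabanets, A. Kolokolova. Learning algorithms from natural proofs. CCC 2016.

[CS16] G. Cohen, I. Shinkar. The complexity of DNF of parities. ITCS 2016.

[DLM⁺08] I. Diakonikolas, H. Lee, K. Matulef, R. Servedio, A. Wan. Efficiently testing sparse $GF(2)$ polynomials. ICALP 2008.

[EKM17] A. Esser, R. Kübler, A. May. LPN decoded. CRYPTO 2017.

[HS07] L. Hellerstein, R. Servedio. On PAC learning algorithms for rich Boolean function classes. *Theoret. Comput. Sci.* 384, 2007.

[HSW90] D. Helmbold, R. Sloan, M. Warmuth. Learning nested differences of intersection-closed concept classes. *Machine Learning* 5, 1990.

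[HSW92] D. Helmbold, R. Sloan, M. Warmuth. Learning integer lattices. *SIAM J. Comput.* 21, 1992.

[KaS09] Z. Karnin, A. Shpilka. Reconstruction of generalized depth-3 arithmetic circuits with bounded top fan-in. CCC 2009.

[KS06] A. Klivans, A. Shpilka. Learning restricted models of arithmetic circuits. *Theory of Computing* 2, 2006.

[KS18] S. Kopparty, S. Srinivasan. Certifying polynomials for $AC^0[\oplus]$ circuits, with applications to lower bounds and circuit compression. *Theory of Computing* 14(12), 2018.

[KV94] M. Kearns, L. Valiant. Cryptographic limitations on learning Boolean formulae and finite automata. *J. ACM* 41, 1994.

[Lit88] N. Littlestone. Learning quickly when irrelevant attributes abound. *Machine Learning* 2, 1988.

[Pan26] S. Pang. A degree–size relation for resolution over polynomials. arXiv:2610.00837.

[Raz87] A. Razborov. Lower bounds on the size of bounded depth circuits over a complete basis with logical addition. *Math. Notes* 41, 1987.

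[Shp09] A. Shpilka. Interpolation of depth-3 arithmetic circuits with two multiplication gates. *SIAM J. Comput.* 38, 2009.

[Smo87] R. Smolensky. Algebraic methods in the theory of lower bounds for Boolean circuit complexity. STOC 1987.

[SS96] R. Schapire, L. Sellie. Learning sparse multivariate polynomials over a field with queries and counterexamples. *J. Comput. Syst. Sci.* 52, 1996.
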